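\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\res}{\mathop{\hbox{\vrule height 7pt width .5pt depth 0pt
\vrule height .5pt width 6pt depth 0pt}}\nolimits}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\wsto}{\stackrel{*}{\rightharpoonup}}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\Rcal}{\mathcal R}
\newcommand{\Crm}{\mathrm C}
\newcommand{\Lrm}{\mathrm L}
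\newcommand{\Wrm}{\mathrm W}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\Ce}{\mathscr C_\e}
\newcommand{\Cb}{\overline{\mathscr C}}
\newcommand{\Eb}{\overline{\mathscr E}}
\newcommand{\one}{\mathbf 1}
\newcommand{\di}{\mathrm d}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dpr}[1]{\langle #1\rangle}
\newcommand{\Msn}{\mathbb M^{n\times n}_{\mathrm{sym}}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[$\Gamma$-convergence of light structures]{$\Gamma$-convergence of light structures\\ with general convex energies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bouchitt\'e conjectured that the rescaled compliance of elastic shapes of volume $\e$ has an explicit convex $\Gamma$-limit as $\e\downarrow0$. For quadratic energies the lower bound is known, but recovery sequences have been constructed only at minimizers of the limit functional, and only in $\Crm^2$-domains. We prove the full $\Gamma$-convergence statement, with exact volume and exact equilibrium, in every dimension and every Lipschitz domain. The energy density may be any coercive convex function, and we allow several load cases, a clamped part of the boundary, and loads depending on $\e$. This answers a question of Babadjian, Iurlano, and Rindler. For a fixed load and an energy of power growth, our assumption on the load is also necessary. If the energy encodes a stress constraint, one critical load level has to be excluded, and we show that the statement can fail at this level. As an application, we derive Michell's minimum-weight problem from stress-constrained design.
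\end{abstract}

\maketitle

\section{Introduction}

How stiff can an elastic structure be if very little material is available and its macroscopic distribution is prescribed? The Optimal Light Structures Conjecture of Bouchitt\'e~\cite{Bou} proposes an answer: as the volume tends to zero, the rescaled compliance should $\Gamma$-converge to a convex functional of the mass distribution, whose integrand is built from singular stresses alone. The conjecture has its roots in Michell's theory of trusses~\cite{Mic} and in the work of Kohn--Strang~\cite{KS} and Allaire--Kohn~\cite{AK}. Related limits were studied by Bourdin--Kohn~\cite{BK} for high-porosity composites and by Olbermann~\cite{Olb1,Olb2} for a penalized volume.

Babadjian, Iurlano, and Rindler~\cite{BIR} treated the energy density $\frac12|\cdot|^2$ in dimensions two and three. They proved the lower bound and, for $\Crm^2$-domains and $\Lrm^2$ boundary tractions, constructed recovery sequences at the \emph{minimizers} of the limit functional. Andreakis, Iurlano, and Rindler~\cite{AIR} recently extended this to all Hooke's laws and all dimensions. Both works obtain the convergence of minima and almost-minimizers, but not $\Gamma$-convergence, since their upper bound uses that the energy density of an optimal structure is constant. Their lower bound relies on the energy being quadratic. Full $\Gamma$-convergence, for general integrands and in any dimension, is posed as an open problem in the introduction of~\cite{BIR}.

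The present work solves this problem.

We first fix the setting. Let $n\ge2$ and let $\Omega\subset\R^n$ be a bounded Lipschitz domain (domains are connected). To treat $m\ge1$ load cases at once, we let strains and stresses take values in $V:=(\Msn)^m$. The divergence, the symmetric gradient $e(u)$, and products with vectors act on each of the $m$ components. The energy density is any function
\begin{equation}\label{eq:j}
 j\colon V\to[0,\infty)\ \text{ convex},\qquad j(0)=0,\qquad j(\xi)\to\infty\ \text{ as }|\xi|\to\infty .
\end{equation}
Its convex conjugate $j^*$ may take the value $+\infty$, which expresses a constraint on the stress. The wave cone and the relaxed integrand are
\[
 \Lambda:=\{\tau\in V:\ \tau k=0\text{ for some }k\in\R^n\setminus\{0\}\},\qquad
 \bar j(\xi):=\sup_{\tau\in\Lambda}\{\dpr{\xi,\tau}-j^*(\tau)\}.
\]
For $m=1$, $\Lambda$ is the set of singular symmetric matrices.

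The structure is clamped on a compact, possibly empty set $\Sigma\subset\partial\Omega$ such that, for some $c>0$,
\begin{equation}\label{eq:Sigma}
 \HH^{n-1}(\Sigma\cap B_r(x))\ge cr^{n-1}\qquad\text{for all }x\in\Sigma,\ 0<r\le1 .
\end{equation}
Fields on $\Omega$ are always extended by zero, and $|E|$ is the Lebesgue measure of a set $E$. Put
\[
 Y(t):=\sup_{|\tau|\le t}\,(j^*(\tau)-1)^+,\qquad t\ge0 .
\]
The loads are distributions $f_\e=-\dive F_\e$ and $f=-\dive F$ on $\R^n\setminus\Sigma$, where, as $\e\downarrow0$,
\begin{equation}\label{eq:load}
 \begin{gathered}
 F_\e\to F\ \text{ in }\Lrm^1(\Omega;V),\qquad |\supp f_\e|=o(\e),\\
 \int_\Omega Y(M\e|F_\e|)\dd x=o(\e)\quad\text{for every }M>0 .
 \end{gathered}
\end{equation}
The main case is that of a fixed load $f_\e=f=-\dive F$, $F\in\Lrm^1(\Omega;V)$. Then~\eqref{eq:load} holds as soon as
\begin{equation}\label{eq:fixed}
 |\supp f|=0\qquad\text{and}\qquad\int_\Omega Y(a|F|)\dd x<\infty\ \text{ for some }a>0 .
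\end{equation}
For a Hooke's law and $\Sigma=\emptyset$, this covers every $f\in\mathrm H^{-1}(\R^n)$ that vanishes on rigid motions and is supported in a Lebesgue-null subset of $\Ob$. No other load can be carried by shapes of arbitrarily small volume. These facts, and the case of point loads, are discussed in Remark~\ref{rem:loads}.

As in~\cite{BIR,AIR}, let $\A_\e$ be the class of Lipschitz domains $\omega\subset\Omega$ with $\partial\Omega\subset\partial\omega$ and $|\omega|=\e$. If $\mu=\e^{-1}\LL^n\res\omega$ with $\omega\in\A_\e$, we set
\[
 \Ce(\mu):=\inf\biggl\{\int j^*(\sigma)\dd\mu:\ \sigma\in\Lrm^1(\mu;V),\ -\dive(\sigma\mu)=f_\e\text{ in }\R^n\setminus\Sigma\biggr\},
\]
and we set $\Ce:=+\infty$ elsewhere on the space $\M^1(\Ob)$ of probability measures on $\Ob$. For $\mu$ in the space $\M^+(\Ob)$ of finite nonnegative measures, let
\[
 \Cb(\mu):=\inf\biggl\{\int\bar j^*(\sigma)\dd\mu:\ \sigma\in\Lrm^1(\mu;V),\ -\dive(\sigma\mu)=f\text{ in }\R^n\setminus\Sigma\biggr\}.
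\]
The least mass needed to carry the load in the limit problem is
\[
 \kappa:=\inf\{\mu(\Ob):\ \mu\in\M^+(\Ob),\ \Cb(\mu)<\infty\}.
\]
If $j^*$ is finite, as it is for every Hooke's law, then so is $\bar j^*$, and the measures $\mu=a|F|\LL^n$ with $a\downarrow0$ show that $\kappa=0$.

Our main result reads as follows.

\begin{thm}\label{thm:main}
Assume~\eqref{eq:j}, \eqref{eq:Sigma}, \eqref{eq:load}, and $\kappa\ne1$. Then $\Ce$ $\Gamma$-converges to $\Cb$ on $\M^1(\Ob)$ with respect to weak* convergence. More precisely:
\begin{enumerate}[(i)]
\item \textbf{Lower bound.} If $\mu_\e\wsto\mu$ in $\M^1(\Ob)$, then
\[
 \Cb(\mu)\le\liminf_{\e\downarrow0}\Ce(\mu_\e).
\]
\item \textbf{Upper bound.} For \emph{every} $\mu\in\M^1(\Ob)$ there are $\omega_\e\in\A_\e$ such that
\[
 \mu_\e:=\frac{\LL^n\res\omega_\e}{\e}\wsto\mu\qquad\text{and}\qquad\lim_{\e\downarrow0}\Ce(\mu_\e)=\Cb(\mu).
\]
Each $\omega_\e$ is obtained from $\Omega$ by removing finitely many disjoint closed balls.
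\item \textbf{Minima and almost-minimizers.} If $\kappa<1$, then
\[
 \lim_{\e\downarrow0}\ \inf_{\M^1(\Ob)}\Ce=\min_{\M^1(\Ob)}\Cb<\infty,
\]
and if $\Ce(\mu_\e)-\inf\Ce\to0$, then every weak* limit point of $\mu_\e$ minimizes $\Cb$ on $\M^1(\Ob)$.
\end{enumerate}
\end{thm}

Theorem~1.1 of~\cite{AIR} is the case of a quadratic $j$, $m=1$, $\Sigma=\emptyset$, a $\Crm^2$-domain, and a fixed $f\in\Lrm^2(\partial\Omega)$, with~(ii) restricted to minimizers of $\Cb$. Part~(i) also holds for $\kappa=1$, whereas~(ii) may then fail, see Remark~\ref{rem:critical}.

Michell's original problem concerns the least weight under a bound on the stress. Since $j^*$ may be an indicator function, it is covered as well.

\begin{cor}\label{cor:Michell}
Let $K\subset V$ be a compact convex neighborhood of $0$ and let $\rho_K$ be the gauge of $\conv(K\cap\Lambda)$. Assume~\eqref{eq:Sigma}, and let $f=-\dive F$ in $\R^n\setminus\Sigma$ with $F\in\Lrm^\infty(\Omega;V)$ and $|\supp f|=0$. Let $v(t)$ be the infimum of $|\omega|$ over all $\omega\in\bigcup_\e\A_\e$ that admit a measurable $\sigma\colon\omega\to K$ with $-\dive(\sigma\one_\omega)=tf$ in $\R^n\setminus\Sigma$. Then
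\[
 \lim_{t\downarrow0}\frac{v(t)}t=\inf\biggl\{\int\rho_K\Bigl(\frac{\di\lambda}{\di|\lambda|}\Bigr)\dd|\lambda|:\ \lambda\in\M(\Ob;V),\ -\dive\lambda=f\text{ in }\R^n\setminus\Sigma\biggr\}.
\]
\end{cor}

For the lower bound, the quadratic compensated compactness used in~\cite{BIR,AIR} is not available. We borrow two ideas from Gennaioli and Rindler~\cite{GR}, who proved the $\Lrm^1$-version of Bouchitt\'e's vanishing mass conjecture: testing with convex functions that are nonnegative on $\Lambda$, and replacing the Fourier transform by the heat flow. As noted in~\cite[Section~3]{AIR}, their theorem does not apply as it stands, because of the scaling and the load. We evolve the stress together with the mass density, which leads to a pointwise Jensen-type inequality (Lemma~\ref{lem:heat}) and a self-contained proof.

For the upper bound, a strategy was sketched in~\cite{Bou}. The obstacle identified in~\cite{BIR} is that an error in the load cannot be corrected on a thin shape without a uniform Korn inequality. We make all corrections \emph{before} removing any material. The stress is first made constant on small cubes, and only then laminated, by exactly divergence-free perturbations. No Hashin--Shtrikman bounds are needed. Divergence-free matrix fields with small support were also constructed, by a different method, in~\cite{ANV}. That work concerns non-symmetric fields and prescribes the distribution of their directions, which does not determine the compliance.

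\section{Preliminaries}

\subsection{Notation}
We write $\dpr{\cdot,\cdot}$ and $|\cdot|$ for the Frobenius product and norm on $V$, and $\M(\Ob;V)$ for the finite $V$-valued measures on $\Ob$. Integrable functions are identified with measures. Unless a smaller open set is named, the divergence is taken in the sense of distributions on all of $\R^n$, so it includes boundary tractions. The space $\Rcal$ consists of the $m$-tuples of rigid motions $x\mapsto Sx+b$, with $S$ skew-symmetric. A compactly supported distribution is \emph{balanced} if it vanishes on $\Rcal$. The divergence of a compactly supported $V$-valued measure is balanced. The mean of $G$ over a cube $Q$ is $G_Q$. The constants $c,C>0$ may differ between occurrences.

\subsection{Convex analysis}
We abbreviate $W:=j^*$. This function is convex, lower semicontinuous, and nonnegative, with $W(0)=0$. Since $j(\xi)\ge c|\xi|-C$, it is finite, hence continuous, near $0$. Fix $r_0>0$ such that $W\le1$ on $\{|\tau|\le r_0\}$, and let
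\[
 \Lambda^\circ:=\Lambda\cap\operatorname{int}\{W<\infty\}.
\]
As $n\ge2$, the cone $\Lambda$ spans $V$. We fix a basis $(b_l)$ of $V$ with $b_l\in\Lambda$ and $|b_l|<r_0$, so that $\pm b_l\in\Lambda^\circ$. The function $\bar j$ is convex and $0\le\bar j\le j$, so it is continuous. The functions
\[
 W_L(\tau):=\sup_{|\xi|\le L}\{\dpr{\xi,\tau}-j(\xi)\}
\]
are convex and Lipschitz, satisfy $W_L(\tau)\ge L|\tau|-C_L$, and increase to $W$ as $L\to\infty$.

\begin{lem}\label{lem:convex}
Let $\eta>0$.
\begin{enumerate}[(a)]
\item For every $\xi\in V$ there is $L$ such that $W_L-\dpr{\xi,\cdot}+\bar j(\xi)+\eta\ge0$ on $\Lambda$.
\item If $\bar j^*(\tau)<\infty$, there is a convex combination $\sum_i\alpha_is_i$ of points $s_i\in\Lambda^\circ$ with $|\sum_i\alpha_is_i-\tau|\le\eta$ and $\sum_i\alpha_iW(s_i)\le\bar j^*(\tau)+\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The sets $\{\tau\in\Lambda:W_L(\tau)-\dpr{\xi,\tau}+\bar j(\xi)+\eta\le0\}$ are compact for $L>|\xi|$ and decrease with $L$. Their intersection is empty by the definition of $\bar j$, so one of them is empty.

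(b) The function $\bar j^*$ is the biconjugate of the function equal to $W$ on $\Lambda$ and to $+\infty$ elsewhere. Its epigraph is therefore the closed convex hull of $\{(s,t):s\in\Lambda,\ t\ge W(s)\}$. Here $\Lambda$ may be replaced by $\Lambda^\circ$: if $s\in\Lambda$, $W(s)<\infty$, and $0\le\alpha<1$, then $\alpha s\in\Lambda^\circ$ and $W(\alpha s)\le W(s)$.
\end{proof}

For $\lambda\in\M(\Ob;V)$ and $\mu\in\M^+(\Ob)$, set $\Eb(\lambda,\mu):=\int\bar j^*(\sigma)\dd\mu$ if $\lambda=\sigma\mu$, and $\Eb(\lambda,\mu):=\infty$ if $\lambda\not\ll\mu$. By convexity, $\Eb$ is subadditive and positively $1$-homogeneous in the pair $(\lambda,\mu)$. Moreover, $\bar j^*\le1$ on the convex hull of the $\pm b_l$. Hence, for some $C_0>0$,
\begin{equation}\label{eq:cheap}
 \Eb(0,\mu)=0,\qquad\Eb(\lambda,C_0|\lambda|)\le C_0|\lambda|(\Ob).
\end{equation}

The function $Y(t)=\sup_{|\tau|\le1}(W(t\tau)-1)^+$ is convex, lower semicontinuous, and nondecreasing, and it vanishes on $[0,r_0]$. We use the Luxemburg norms
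\[
 \|G\|_\e:=\inf\biggl\{a>0:\ \int_{\R^n}Y\Bigl(\frac{\e|G|}a\Bigr)\dd x\le\e\biggr\}.
\]
They are monotone in $|G|$ and satisfy $\|G\|_\e\le\e\|G\|_\infty/r_0$. By Jensen's inequality, they do not increase under convolution with a probability density or under averaging on the cubes of a grid. The last condition in~\eqref{eq:load} implies $\|F_\e\|_\e\to0$. Since $W\le1+Y(|\cdot|)$ and $Y$ is convex, every measurable set $T$ satisfies
\begin{equation}\label{eq:solid}
 \frac1\e\int_TW(\e G)\dd x\le\frac{|T|}\e+\|G\|_\e\qquad\text{if }\|G\|_\e<1 .
\end{equation}

\subsection{Compensated compactness}
Let $P_t$ be the heat semigroup on $\R^n$. For a convex $\Psi\colon V\to\R$, put $\widehat\Psi(\tau,\theta):=\theta\Psi(\tau/\theta)$ for $\theta>0$, and $\widehat\Psi(0,0):=0$. This function is convex, so it obeys Jensen's inequality. For divergence-free fields, the inequality survives multiplication by a weight that separates large densities from small ones.

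\begin{lem}\label{lem:heat}
Let $\Psi\in\Crm^\infty(V)$ have positive definite Hessian and be positive on $\Lambda$, and let $R>0$. There is $\delta\in(0,\frac12]$ such that
\[
 H(\theta):=\frac{\theta^\delta}{1+\theta^\delta},\qquad\Phi(\tau,\theta):=H(\theta)\,\widehat\Psi(\tau,\theta)
\]
satisfy
\[
 \Phi(P_T\tau,P_T\theta)\le P_T\bigl[\Phi(\tau,\theta)\bigr]\qquad\text{in }\R^n
\]
for all $T>0$, $\theta\in\Lrm^1(\R^n)$, and $\tau\in\Lrm^1(\R^n;V)$ with $|\tau|\le R\theta$ and $\dive\tau=0$.
\end{lem}

\begin{proof}
We may assume $\theta\not\equiv0$. For $t>0$, the functions $\theta_t:=P_t\theta>0$ and $\tau_t:=P_t\tau$ are smooth. Set
\[
 s:=\frac{\tau_t}{\theta_t},\qquad y:=\nabla\theta_t,\qquad Z_i:=\partial_i\tau_t-y_is,\qquad|Z|^2:=\sum_{i=1}^n|Z_i|^2 .
\]
Then $|s|\le R$, and $\dive\tau_t=0$ reads
\begin{equation}\label{eq:constraint}
 \sum_{i=1}^nZ_ie_i=-sy .
\end{equation}
At $(\tau_t,\theta_t)$, the first and second derivatives of $\widehat\Psi$ in the direction $(\partial_i\tau_t,y_i)$ are
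\[
 y_i\Psi(s)+\dpr{D\Psi(s),Z_i}\qquad\text{and}\qquad\theta_t^{-1}D^2\Psi(s)[Z_i,Z_i].
\]
Furthermore, $\theta H'=aH$ and $2\theta H'+\theta^2H''=abH$, where
\[
 a:=\delta(1-H)\in(0,\delta],\qquad b:=1+\delta(1-2H)\in[\tfrac12,\tfrac32].
\]
Hence $v_t:=\Phi(\tau_t,\theta_t)$ satisfies $(\Delta-\partial_t)v_t=\theta_t^{-1}H(\theta_t)\,\mathcal Q$, with
\[
 \mathcal Q=\sum_iD^2\Psi(s)[Z_i,Z_i]+2a\sum_iy_i\dpr{D\Psi(s),Z_i}+ab|y|^2\Psi(s).
\]

We claim that $\mathcal Q\ge0$ if $\delta$ is small. Fix $c,L>0$ such that, for $|s|\le R$, we have $D^2\Psi(s)\ge c$, $|\Psi(s)|\le L$, $|D\Psi(s)|\le L$, and also $\Psi(s)\ge2c$ if $s\in\Lambda$. For $\delta\le c^2/(4L^2)$, Young's inequality gives
\[
 \mathcal Q\ge\frac c2|Z|^2+a|y|^2\Bigl(b\Psi(s)-\frac c2\Bigr).
\]
This is nonnegative if $\Psi(s)\ge c$. Otherwise, $s$ lies in the compact set $\{|s|\le R,\ \Psi(s)\le c\}$, which does not meet $\Lambda$. On this set $|y|\le C|sy|$, so~\eqref{eq:constraint} yields $|y|\le C_1|Z|$, with $C_1$ depending only on $\Psi$ and $R$. Thus
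\[
 \mathcal Q\ge\tfrac12\bigl(c-\delta C_1^2(3L+c)\bigr)|Z|^2,
\]
and the claim follows.

So $v_t$ is a subsolution of the heat equation. As $|v_t|\le L\theta_t$, it is bounded for $t$ away from $0$, and the maximum principle gives $v_T\le P_{T-t}v_t$ for $0<t<T$. Finally, $\Phi$ has bounded gradient on the convex cone $\{|\tau|\le R\theta\}$, so $v_t\to\Phi(\tau,\theta)$ in $\Lrm^1(\R^n)$ as $t\downarrow0$. This proves the lemma.
\end{proof}

\subsection{Stress fields with prescribed divergence}
For a finite measure $\nu\ge0$, let $I\nu(x):=\int|x-y|^{1-n}\dd\nu(y)$. On bounded sets, the $\Lrm^p$-norm of $I\nu$ is at most $C\nu(\R^n)$ for $1\le p<n/(n-1)$. The following pointwise form of the Korn--Poincar\'e inequality goes back to Reshetnyak~\cite{Res}. We include a short proof.

\begin{lem}\label{lem:Korn}
Let $D\subset\R^n$ be a bounded domain that is Lipschitz or star-shaped with respect to a ball. For every smooth displacement $u$ on $\R^n$ there is $\pi\in\Rcal$ such that
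\begin{equation}\label{eq:Korn}
 |u-\pi|\le C\,I\bigl(|e(u)|\one_D\bigr)\qquad\text{on }\overline D .
\end{equation}
In the star-shaped case, $C$ depends on $D$ only through an upper bound for the ratio of its diameter to the radius of the ball.
\end{lem}

\begin{proof}
We may take $m=1$. Let $D$ be star-shaped with respect to the ball $B$, and let $\phi\in\Crm_c^\infty(B)$ have integral $1$. The map $u_0(x):=\int\bigl(u(y)\cdot(x-y)\bigr)\nabla\phi(y)\dd y$ is affine, and $e(u_0)=-\int\phi\,e(u)\dd y$. For $x\in D$ we have
\begin{align*}
 |u(x)-u_0(x)|&=\biggl|\int\bigl((u(x)-u(y))\cdot(x-y)\bigr)\nabla\phi(y)\dd y\biggr|\\
 &\le C\int_B|x-y|\int_{[x,y]}|e(u)|\dd\HH^1\dd y\le C\,I\bigl(|e(u)|\one_D\bigr)(x),
\end{align*}
where the last step uses polar coordinates around $x$. On $D$, the map $u_0$ differs from a rigid motion by at most $C\|e(u)\|_{\Lrm^1(D)}\le CI(|e(u)|\one_D)$. This gives~\eqref{eq:Korn} in $D$, and by continuity in $\overline D$. The statement on $C$ follows by scaling.

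A bounded Lipschitz domain is a finite union of such star-shaped domains~\cite[Section~1.1.9]{Maz}. The rigid motions of two overlapping pieces differ by at most $C\|e(u)\|_{\Lrm^1(D)}$, as one sees by integrating~\eqref{eq:Korn} over the overlap. Since $D$ is connected, any one of them serves as $\pi$.
\end{proof}

\begin{lem}\label{lem:div}
Let $D$ be a bounded Lipschitz domain and let $g$ be balanced. In each of the following cases there is $G\in\Lrm^1(D;V)$ with $-\dive G=g$ and the stated bound.
\begin{enumerate}[(a)]
\item If $g$ is a finite measure on $\overline D$, then $|G|\le C\,I|g|$.
\item If $g\in\Wrm^{1,q}(D)^*$ with $1<q<\infty$, then $\|G\|_{\Lrm^{q/(q-1)}}\le C\|g\|_{\Wrm^{1,q}(D)^*}$.
\item If $g\in\Lrm^\infty(\partial D,\HH^{n-1})$, then $\|G\|_\infty\le C\|g\|_\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
We apply the Hahn--Banach theorem to the functional $e(u)\mapsto g(u)$, defined for smooth $u$. In case~(a), Lemma~\ref{lem:Korn} and Fubini's theorem give $|g(u)|\le C\int_D|e(u)|\,I|g|\dd x$. In case~(b) we use Korn's inequality $\inf_{\pi\in\Rcal}\|u-\pi\|_{\Wrm^{1,q}(D)}\le C\|e(u)\|_{\Lrm^q(D)}$, see for instance~\cite{DRS}. In case~(c), the trace inequality $\|u\|_{\Lrm^1(\partial D)}\le C(\|u\|_{\Lrm^1(D)}+\|e(u)\|_{\Lrm^1(D)})$, see~\cite{Bab}, together with~\eqref{eq:Korn} gives $|g(u)|\le C\|g\|_\infty\|e(u)\|_{\Lrm^1(D)}$.
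\end{proof}

\begin{rem}[Admissible loads]\label{rem:loads}
(a) Condition~\eqref{eq:fixed} implies~\eqref{eq:load} with $F_\e=F$, by dominated convergence. Indeed, $\e^{-1}Y(M\e|F|)$ tends to zero pointwise, and it is at most $(M/a)Y(a|F|)$ once $M\e\le a$. By Lemma~\ref{lem:div}, \eqref{eq:fixed} holds for every balanced $f\in\Lrm^\infty(\partial\Omega)$, whatever $j$ is. If $j$ has power growth, that is, $c|\xi|^q-C\le j(\xi)\le C(1+|\xi|^q)$ for some $q>1$, then it holds for every balanced $f\in\Wrm^{1,q}(\Omega)^*$ with $|\supp f|=0$.

(b) Suppose that $Y(c|\tau|)\le C(1+W(\tau))$ for all $\tau$. This is so if $j$ has power growth, if $j$ is radial, or if $\{W<\infty\}$ is bounded. Then~\eqref{eq:fixed} is necessary: if a fixed distribution $f$ satisfies $\Ce\not\equiv\infty$ for arbitrarily small $\e$, then~\eqref{eq:fixed} holds for some $F$. Indeed, $\supp f\subset\overline\omega$ and $|\overline\omega|=\e$ for the corresponding shapes, and we may take $F=\sigma\one_\omega/\e$ for any one admissible stress of finite energy.

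(c) Let $f$ be a balanced measure supported on finitely many points of $\Omega$, and let $f_\e$ be its mollification at a scale $r_\e$ with $\e^{1/(n-1)}\ll r_\e\ll\e^{1/n}$. Then~\eqref{eq:load} holds for every $j$. To see this, take $F$ from Lemma~\ref{lem:div}(a) on a Lipschitz domain $D\Subset\Omega$. Its mollification satisfies $\e\|F_\e\|_\infty\le C\e r_\e^{1-n}\to0$.
\end{rem}

\section{Lower bound}

The next proposition is the counterpart, in the scaling of the compliance problem, of the compensated compactness result in~\cite[Section~3]{GR}. In this section $\e$ runs through any sequence tending to zero.

\begin{prop}\label{prop:vanishing}
Let $\mu_\e=\one_{\omega_\e}/\e$ for measurable sets $\omega_\e\subset\Omega$ with $|\omega_\e|=\e$, and let $\sigma_\e\mu_\e$ be bounded in $\Lrm^1(\R^n;V)$. Let $G_\e$ be bounded and equi-integrable in $\Lrm^1(\R^n;V)$ and supported in a fixed ball. Assume that $\dive(\sigma_\e\mu_\e-G_\e)=0$ in an open set $O\subset\R^n$. If $\Psi\colon V\to\R$ is convex, Lipschitz, and nonnegative on $\Lambda$, then
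\[
 \liminf_{\e\downarrow0}\int\varphi\,\Psi(\sigma_\e)\dd\mu_\e\ge0\qquad\text{for all }\varphi\in\Crm_c(O),\ \varphi\ge0 .
\]
\end{prop}

\begin{proof}
\emph{Step 1: Reductions.} Let $\zeta\in\Crm_c^\infty(O)$ equal $1$ on $\supp\varphi$. The divergence of $\zeta(\sigma_\e\mu_\e-G_\e)$ is $(\sigma_\e\mu_\e-G_\e)\nabla\zeta$, which is balanced and bounded in $\Lrm^1$. By Lemma~\ref{lem:div}(a) on a large ball, it equals $\dive G'_\e$ with $G'_\e$ bounded in $\Lrm^p$ for some $p>1$. Replacing $\sigma_\e$ by $\zeta\sigma_\e$ and $G_\e$ by $\zeta G_\e+G'_\e$, we may assume that $O=\R^n$.

If $\varrho_\eta$ is an even mollifier at scale $\eta$, then $\Psi_\eta:=\varrho_\eta*\Psi+\eta\sqrt{1+|\cdot|^2}$ is Lipschitz and satisfies $\Psi<\Psi_\eta\le\Psi+C\eta(1+|\cdot|)$. We may therefore also assume that $\Psi$ is as in Lemma~\ref{lem:heat}. After passing to a subsequence, $\Psi(\sigma_\e)\mu_\e\wsto\gamma$, and we have to show that $\gamma\ge0$.

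\emph{Step 2: Heat flow.} Fix $R,T>0$, take $H$ from Lemma~\ref{lem:heat}, and set
\[
 \tau_\e:=\sigma_\e\mu_\e-G_\e,\qquad\theta_\e:=\mu_\e+\frac{|\tau_\e|}R,\qquad v_\e:=H(\sqrt\e\,\theta_\e)\,\widehat\Psi(\tau_\e,\theta_\e).
\]
We apply that lemma to $(\sqrt\e\,\tau_\e,\sqrt\e\,\theta_\e)$ and divide by $\sqrt\e$. Since $P_T\theta_\e$ is bounded uniformly in $\e$, this gives
\begin{equation}\label{eq:smoothed}
 P_Tv_\e\ge-C_R\,H(\sqrt\e\,P_T\theta_\e)\,P_T\theta_\e\longrightarrow0 .
\end{equation}
On $\omega_\e$ we have $\sqrt\e\,\theta_\e\ge\e^{-1/2}$ and, by convexity,
\[
 \widehat\Psi(\tau_\e,\theta_\e)\le\frac1\e\Psi(\sigma_\e-\e G_\e)+\Psi(0)\frac{|\tau_\e|}R .
\]
Outside $\omega_\e$ we have $\theta_\e=|G_\e|/R$. Hence $v_\e\le\Psi(\sigma_\e)\mu_\e+\Psi(0)|\tau_\e|/R+r_\e$ in $\R^n$, where
\[
 r_\e:=\Lip(\Psi)|G_\e|\one_{\omega_\e}+C_R\bigl(1-H(\e^{-1/2})\bigr)\theta_\e+C_RH\bigl(\sqrt\e\,|G_\e|/R\bigr)|G_\e| .
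\]
By the equi-integrability of $G_\e$, and since $H(0)=0$ and $H(\infty)=1$, we have $r_\e\to0$ in $\Lrm^1$. Thus~\eqref{eq:smoothed} yields
\[
 P_T\gamma\ge-CT^{-n/2}\,\frac{\Psi(0)}R\,\sup_\e\|\tau_\e\|_{\Lrm^1},
\]
with $C$ depending only on $n$. Letting $R\to\infty$ and then $T\downarrow0$, we find $\gamma\ge0$.
\end{proof}

\begin{prop}\label{prop:liminf}
If $\mu_\e\wsto\mu$ in $\M^1(\Ob)$, then $\Cb(\mu)\le\liminf_{\e\downarrow0}\Ce(\mu_\e)$.
\end{prop}

\begin{proof}
Assume that the lower limit $E$ is finite. Along a subsequence there are admissible stresses $\sigma_\e$ with $\int W(\sigma_\e)\dd\mu_\e\to E$. Since $W\ge|\cdot|-C$, the fields $\sigma_\e\mu_\e$ are bounded in $\Lrm^1$. We may suppose that $\sigma_\e\mu_\e\wsto\lambda$ and $W(\sigma_\e)\mu_\e\wsto\gamma$. Then $\gamma(\Ob)=E$, and $-\dive\lambda=f$ in $O:=\R^n\setminus\Sigma$.

Apply Proposition~\ref{prop:vanishing} with $G_\e=F_\e$ and with $\Psi$ the function in Lemma~\ref{lem:convex}(a). Using $W_L\le W$ and letting $\eta\downarrow0$, we obtain
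\[
 \gamma\ge\dpr{\xi,\lambda}-\bar j(\xi)\mu\qquad\text{as measures on $O$, for every }\xi\in V .
\]
If $A\subset O$ is a Borel set with $\mu(A)=0$, then $\dpr{\xi,\lambda(A)}\le\gamma(A)$ for all $\xi$, so $\lambda(A)=0$. Thus $\lambda\res O=\sigma\mu$, with $\sigma=0$ on $\Sigma$. Taking densities, and then the supremum over a countable dense set of $\xi$, we get $\frac{\di\gamma}{\di\mu}\ge\bar j^*(\sigma)$ $\mu$-almost everywhere. Therefore $E\ge\int\bar j^*(\sigma)\dd\mu\ge\Cb(\mu)$.
\end{proof}

\section{Construction of light structures}\label{sc:construction}

The set $\Sigma$ plays no role in this section. We are given fields with
\begin{equation}\label{eq:standing}
 F_\e\to F\ \text{ in }\Lrm^1(\Omega;V),\qquad|\supp\dive F_\e|=o(\e),\qquad\|F_\e\|_\e\to0 .
\end{equation}

\subsection{Finite mixtures}
We begin by reducing to structures in which the stress takes finitely many values, all in the wave cone.

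\begin{defn}
A \emph{mixture} is a finite family of pairs $(s_i,\rho_i)$ with $s_i\in\Lambda^\circ$ and $0\le\rho_i\in\Lrm^1(\Omega)$. Its \emph{density}, \emph{stress}, and \emph{energy} are, respectively,
\[
 \rho:=\sum_i\rho_i,\qquad\ell:=\sum_i\rho_is_i,\qquad E:=\sum_iW(s_i)\int_\Omega\rho_i\dd x .
\]
\end{defn}

\begin{rem}\label{rem:basis}
Every $G\in\Lrm^1(\Omega;V)$ is the stress of a mixture with values $\pm b_l$ whose mass $\int\rho\dd x$ and energy are at most $C\|G\|_{\Lrm^1}$. It suffices to split the coordinates of $G$ in the basis $(b_l)$ into positive and negative parts.
\end{rem}

As $\Omega$ is Lipschitz, there are finitely many open sets $O_i$ covering $\Ob$ and open balls $B_i$ such that $(\Ob\cap O_i)+tB_i\subset\Omega$ for all small $t>0$. Choose nonnegative $\zeta_i\in\Crm_c^\infty(O_i)$ with $\sum_i\zeta_i=1$ near $\Ob$, and probability densities $\varrho_i\in\Crm_c^\infty(B_i)$. For a measure $\nu$ on $\Ob$, define
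\[
 S_t\nu:=\sum_i\varrho_{i,t}*(\zeta_i\nu)\in\Crm_c^\infty(\Omega),\qquad\varrho_{i,t}:=t^{-n}\varrho_i(\cdot/t).
\]
Then $S_t\nu\wsto\nu$ as $t\downarrow0$, with convergence in $\Lrm^1$ if $\nu\in\Lrm^1$.

\begin{lem}\label{lem:density}
Let $\nu\in\M(\Ob;V)$ be divergence-free. There are divergence-free fields $\nu_t\in\Lrm^1(\Omega;V)$ with $\|\nu_t-S_t\nu\|_{\Lrm^1}\to0$. If $\nu\in\Lrm^1(\Omega;V)$, then each $\nu_t$ can be chosen in $\Lrm^\infty(\Omega;V)$.
\end{lem}

\begin{proof}
The smooth functions $g_t:=\dive S_t\nu=\sum_i\varrho_{i,t}*(\nu\nabla\zeta_i)$ are balanced and bounded in $\Lrm^1$, and $g_t\wsto\nu\sum_i\nabla\zeta_i=0$. For $q>n$, the space $\Wrm^{1,q}(\Omega)$ embeds compactly into $\Crm(\Ob)$, so $g_t\to0$ in $\Wrm^{1,q}(\Omega)^*$. We take $G_t$ from Lemma~\ref{lem:div}(b) and put $\nu_t:=S_t\nu+G_t$. If $\nu\in\Lrm^1$, then $g_t\to0$ in $\Lrm^1$, and we use Lemma~\ref{lem:div}(a) instead. Each $G_t$ is then bounded, and $\|G_t\|_{\Lrm^1}\le C\|g_t\|_{\Lrm^1}$.
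\end{proof}

\begin{prop}\label{prop:mixtures}
Let $\Eb(\lambda,\mu)<\infty$ and $\dive\lambda=\dive F$. There are mixtures whose densities $\rho^t$, stresses $\ell^t$, and energies $E^t$ satisfy
\[
 \dive\ell^t=\dive F,\qquad\rho^t\wsto\mu\ \text{ as }t\downarrow0,\qquad\limsup_{t\downarrow0}E^t\le\Eb(\lambda,\mu).
\]
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:density} to $\nu:=\lambda-F$ and set $\ell^t:=F+\nu_t$. Then $\dive\ell^t=\dive F$ and $\|\ell^t-S_t\lambda\|_{\Lrm^1}\to0$.

For each $t$, choose a grid of cubes $Q$ so fine that $S_t\mu$ and $S_t\lambda$ differ from their cube averages by at most $t$ in $\Lrm^1$, and that every cube with $a_Q:=\int_QS_t\mu\dd x>0$ lies in $\Omega$. Write $\lambda=\sigma\mu$. The functions $\varphi_Q(y):=\int_QS_t\delta_y\dd x$ form a partition of unity on $\Ob$, and
\[
 a_Q=\int\varphi_Q\dd\mu,\qquad\int_QS_t\lambda\dd x=\int\varphi_Q\,\sigma\dd\mu=:a_Q\sigma_Q .
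\]
We discard the cubes with $a_Q=0$. By Jensen's inequality, $\sum_Qa_Q\bar j^*(\sigma_Q)\le\Eb(\lambda,\mu)$.

Lemma~\ref{lem:convex}(b), with $\tau=\sigma_Q$ and $\eta=t$, provides weights $\alpha_{Q,i}$ and points $s_{Q,i}$. Consider the mixture of all pairs $(s_{Q,i},\alpha_{Q,i}a_Q|Q|^{-1}\one_Q)$. Its density and stress are within $Ct$ of $S_t\mu$ and $S_t\lambda$ in $\Lrm^1$, and its energy is at most $\Eb(\lambda,\mu)+Ct$. By Remark~\ref{rem:basis}, we can make the stress equal to $\ell^t$ by adding a mixture whose mass and energy tend to zero.
\end{proof}

\subsection{Laminates}
The next lemma is a lamination construction of the kind familiar from convex integration, compare~\cite{MP,ST}. We laminate successively, so that layers do not cross. At a crossing the stresses would add up, and $W$ could be infinite there.

\begin{lem}\label{lem:laminate}
Let $s_1,\dots,s_N\in\Lambda$ and $t_1,\dots,t_N\in[0,1]$, and set $\tau_l:=\sum_{i\le l}t_is_i$ for $0\le l\le N$. Let $D$ be a bounded open set and $\eta>0$. There are a divergence-free $w\in\Crm_c^\infty(D;V)$ and disjoint open sets $D_0,\dots,D_N\subset D$ such that:
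\begin{enumerate}[(a)]
\item $\tau_N+w=0$ on $D_0$, and $\tau_N+w=\tau_{i-1}+s_i$ on $D_i$ for $i\ge1$;
\item $|D_i|\le t_i|D|+\eta$ for $i\ge1$, and $|D\setminus\bigcup_{i=0}^ND_i|\le\eta$;
\item all values of $\tau_N+w$ lie within distance $\eta$ of $\{0\}\cup\bigcup_{i=1}^N(\tau_{i-1}+[0,1]s_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
We argue by induction, the case $N=0$ being trivial. Let $s:=s_N$, and let $k$ be a unit vector with $sk=0$. With $\partial_k:=k\cdot\nabla$, define for scalar $\phi$, in each of the $m$ components,
\[
 \mathcal P\phi:=(\partial_k^2\phi)\,s-(s\nabla\partial_k\phi)\otimes k-k\otimes(s\nabla\partial_k\phi)+\dpr{s,\nabla^2\phi}\,k\otimes k .
\]
This field is symmetric. It is divergence-free, because the divergences of the first two terms cancel, as do those of the last two.

Let $\chi\colon\R\to[0,1]$ be smooth and $1$-periodic with mean $t_N$, and equal to $0$ or $1$ on open intervals that fill almost all of the period. Let $\vartheta$ be periodic with $\vartheta''=\chi-t_N$. Let $\zeta\in\Crm_c^\infty(D;[0,1])$ equal $1$ on an open set $D'$ that fills almost all of $D$. For $\phi(x):=M^{-2}\zeta(x)\vartheta(Mk\cdot x)$, the relation $sk=0$ gives
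\[
 \tau_N+\mathcal P\phi=\tau_{N-1}+\bigl((1-\zeta)t_N+\zeta\chi(Mk\cdot x)\bigr)s+O(1/M),
\]
where the error is uniform and vanishes on $D'$. For suitable $\chi$ and $\zeta$ and large $M$, the error is at most $\eta$, and the field equals $\tau_{N-1}+s$ and $\tau_{N-1}$, respectively, on disjoint open sets $D_N$ and $\widetilde D$ with
\[
 |D_N|\le t_N|D|+\eta,\qquad|D\setminus(D_N\cup\widetilde D)|\le\eta/2 .
\]
We add to $\mathcal P\phi$ the field given by the induction hypothesis for $\widetilde D$ and $\eta/2$.
\end{proof}

\subsection{Piecewise constant stresses}
Lemma~\ref{lem:laminate} starts from a constant stress. The following lemma produces one without changing the load.

\begin{lem}\label{lem:freeze}
For every $a\in(0,1)$ there are $C_a>0$ and a probability density $\psi$ on $\R^n$ with the following property. Let $Q$ be an open cube of side $h$, let $Q'$ be the concentric open cube of volume $a|Q|$, and let $\tau\in\Lrm^1(Q;V)$ be divergence-free in $Q$. Then there is $w\in\Lrm^1(Q;V)$, divergence-free in $\R^n$, such that $\tau+w=\tau_Q$ on $Q'$ and
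\[
 |w|\le z+\psi_h*z+C_az_Q,\qquad\text{where }z:=|\tau-\tau_Q|\one_Q,\quad\psi_h:=h^{-n}\psi(\cdot/h).
\]
\end{lem}

\begin{proof}
By scaling we may take $h=1$. Let $\zeta\in\Crm_c^\infty(Q;[0,1])$ equal $1$ near $\overline{Q'}$. The function
\[
 g:=\dive\bigl(\zeta(\tau_Q-\tau)\bigr)=(\tau_Q-\tau)\nabla\zeta
\]
is balanced and supported in the Lipschitz domain $Q\setminus\overline{Q'}$. Lemma~\ref{lem:div}(a) gives a field $G$ on this domain with $-\dive G=g$ and $|G|\le C_1Iz$, where $C_1$ is independent of $\tau$. Set $w:=\zeta(\tau_Q-\tau)+G$. Choose $r>0$ such that $\psi(x):=C_1|x|^{1-n}\one_{\{|x|<r\}}$ has integral $1$. Then $C_1Iz\le\psi*z+C_1r^{1-n}z_Q$.
\end{proof}

\subsection{Recovery sequences for mixtures}
For $\mu\in\M^+(\Ob)$ of mass at most $1$, we define the probability measure
\[
 \widehat\mu:=\mu+\frac{1-\mu(\Ob)}{|\Omega|}\,\LL^n\res\Omega .
\]
We call $\omega$ \emph{perforated} if it is obtained from $\Omega$ by removing finitely many disjoint closed balls contained in $\Omega$. Such a set is a Lipschitz domain with $\partial\Omega\subset\partial\omega$.

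\begin{prop}\label{prop:recovery}
Assume~\eqref{eq:standing}. Consider a mixture with density $\rho$, stress $\ell$, and energy $E$, such that $\int\rho\dd x<1$ and $\dive\ell=\dive F$. For small $\e$ there are perforated sets $\omega_\e\in\A_\e$ and fields $\sigma_\e\in\Lrm^1(\Omega;V)$ such that $\mu_\e:=\one_{\omega_\e}/\e$ satisfies
\[
 \mu_\e\wsto\widehat\rho,\qquad\dive(\sigma_\e\mu_\e)=\dive F_\e,\qquad\limsup_{\e\downarrow0}\int W(\sigma_\e)\dd\mu_\e\le E .
\]
\end{prop}

\begin{proof}
\emph{Step 1: Adjusting the load.} Apply the second part of Lemma~\ref{lem:density} to $\nu:=\ell-F$. Let $t(\e)\downarrow0$ so slowly that $\e\|\nu_{t(\e)}\|_\infty\to0$. Then $\ell_\e:=F_\e+\nu_{t(\e)}$ satisfies
\[
 \dive\ell_\e=\dive F_\e,\qquad\ell_\e\to\ell\ \text{ in }\Lrm^1,\qquad\|\ell_\e\|_\e\to0 .
\]
By Remark~\ref{rem:basis}, applied to $\ell_\e-\ell$, the field $\ell_\e$ is the stress of a mixture $(s_i,\rho_{i,\e})_{i=1}^N$ in which $N$ and the $s_i$ do not depend on $\e$. Its density $\rho_\e$ tends to $\rho$ in $\Lrm^1$, and its energy $E_\e$ tends to $E$. In particular, $\int\rho_\e\dd x\le1$ for small $\e$, and
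\[
 \alpha_\e:=\sup_{|A|\le\sqrt\e}\int_A\rho_\e\dd x\to0,\qquad\beta_\e:=\sqrt\e+\sqrt{\alpha_\e}\to0 .
\]

\emph{Step 2: Choice of the grid.} Fix $\e$ and let $a:=1-\e^2$. Consider a grid of open cubes of side $h$, and set $z:=|\ell_\e-(\ell_\e)_Q|$ on each cube $Q$. Call $Q$ \emph{good} if
\begin{equation}\label{eq:good}
 Q\subset\Omega\setminus\supp\dive F_\e,\qquad C_az_Q\le1,\qquad\e(\rho_\e)_Q\le\beta_\e .
\end{equation}
The set $\Omega\setminus\supp\dive F_\e$ is open, and $\|z\|_{\Lrm^1}\to0$ as $h\downarrow0$. We can therefore fix $h=h_\e\le\e$ such that the cubes violating one of the first two conditions cover a part of $\Omega$ of measure at most $|\supp\dive F_\e|+\e^2$.

The union $A$ of the cubes violating the third condition satisfies $|A|\le(\e/\beta_\e)\int_A\rho_\e\dd x$. This gives first $|A|\le\sqrt\e$, and then $|A|\le\e\sqrt{\alpha_\e}$. With $Q'$ as in Lemma~\ref{lem:freeze}, we conclude that
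\begin{equation}\label{eq:T}
 |T_\e|=o(\e),\qquad\text{where }T_\e:=\Omega\setminus\bigcup_{Q\text{ good}}Q' .
\end{equation}
The set $T_\e$ will be filled completely with material.

\emph{Step 3: The stress.} Apply Lemma~\ref{lem:freeze} to $\ell_\e$ on every good cube, and add the resulting fields to $\ell_\e$. We obtain $\ell'_\e$ with $\dive\ell'_\e=\dive F_\e$ and $\ell'_\e=(\ell_\e)_Q$ on $Q'$ for every good $Q$. Moreover, $|\ell'_\e-\ell_\e|\le z+\psi_h*z+1$ and $\|z\|_\e\le2\|\ell_\e\|_\e$, so that
\[
 \|\ell'_\e\|_\e\le5\|\ell_\e\|_\e+\e/r_0\to0 .
\]

For every good $Q$, apply Lemma~\ref{lem:laminate} with
\[
 D:=Q',\qquad t_i:=\e(\rho_{i,\e})_Q,\qquad\eta:=\e^2|Q|\le\e^2 .
\]
Note that $\sum_it_i\le\beta_\e$ and $\tau_N=\e(\ell_\e)_Q$. Let $\sigma_\e$ be the sum of $\e\ell'_\e$ and all the resulting fields $w$. Then $\dive\sigma_\e=\e\dive F_\e$. On $T_\e$ we have $\sigma_\e=\e\ell'_\e$, so~\eqref{eq:solid} and~\eqref{eq:T} give
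\[
 \frac1\e\int_{T_\e}W(\sigma_\e)\dd x\to0 .
\]
The compact set $\bigcup_i[0,1]s_i$ lies in the interior of $\{W<\infty\}$, so $W$ is bounded and Lipschitz in a neighborhood of it. Since $|\tau_i|\le C\beta_\e$, Lemma~\ref{lem:laminate} yields, for small $\e$ and every good $Q$,
\[
 \int_{Q'}W(\sigma_\e)\dd x\le\e\sum_i\bigl(W(s_i)+C\beta_\e\bigr)\int_Q\rho_{i,\e}\dd x+C\e^2|Q|,
\]
with $C$ independent of $\e$ and $Q$. Summing over the good cubes, we obtain
\begin{equation}\label{eq:energy}
 \frac1\e\int_\Omega W(\sigma_\e)\dd x\le E_\e+o(1)=E+o(1).
\end{equation}

\emph{Step 4: The shape.} Let $U_\e$ be the union of the good cubes, and define $c_\e\in\R$ by
\begin{equation}\label{eq:volume}
 |T_\e|+\e\int_{U_\e}(\rho_\e+c_\e)\dd x=\e .
\end{equation}
By~\eqref{eq:T}, $c_\e\to(1-\int\rho\dd x)/|\Omega|>0$. In each good cube, $\sigma_\e$ vanishes on the open set $D_0$ of Lemma~\ref{lem:laminate}. By Vitali's covering theorem, $D_0$ contains a finite union $K_Q$ of disjoint closed balls with
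\[
 |Q'\setminus K_Q|\le\e\int_Q\rho_\e\dd x+(N+2)\e^2|Q| .
\]
For small $\e$ we have $(N+2)\e\le c_\e$ and $\beta_\e+\e c_\e<1-\e^2$. By reducing the radii of the balls continuously, we can thus arrange that
\begin{equation}\label{eq:cube}
 |Q'\setminus K_Q|=\e\int_Q(\rho_\e+c_\e)\dd x .
\end{equation}
Set $\omega_\e:=\Omega\setminus\bigcup_{Q\text{ good}}K_Q$. Then $|\omega_\e|=\e$ by~\eqref{eq:volume}. Since $\sigma_\e$ vanishes outside $\omega_\e$, we have $\sigma_\e\mu_\e=\sigma_\e/\e$. This gives the equilibrium equation, and~\eqref{eq:energy} gives the energy bound. Finally, $\mu_\e\wsto\widehat\rho$ follows from~\eqref{eq:T}, \eqref{eq:cube}, and $h_\e\to0$.
\end{proof}

\section{Proof of the main theorem}

To apply Section~\ref{sc:construction} to a clamped structure, we replace the reaction on $\Sigma$ by a bounded traction.

\begin{lem}\label{lem:reaction}
Assume~\eqref{eq:Sigma}. Let $\nu\in\M(\Ob;V)$ satisfy $|\nu|(\Sigma)=0$ and $\dive\nu=0$ in $\R^n\setminus\Sigma$. For every $\eta>0$ there are $\nu'\in\M(\Ob;V)$ and $G\in\Lrm^\infty(\Omega;V)$ such that
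\[
 |\nu'|(\Ob)\le\eta,\qquad\dive(\nu-\nu')=\dive G,\qquad\supp\dive G\subset\Sigma .
\]
\end{lem}

\begin{proof}
If $\Sigma=\emptyset$, take $\nu'=0$ and $G=0$. Otherwise, let $x\in\Sigma$ and let $r>0$ be small. We first show that
\begin{equation}\label{eq:rigid}
 \sup_{B_{3r}(x)}|\pi|\le Cr^{1-n}\int_{\Sigma\cap B_r(x)}|\pi|\dd\HH^{n-1}\qquad\text{for all }\pi\in\Rcal .
\end{equation}
We may take $m=1$ and $\pi(y)=S(y-x)+b$ with $r|S|+|b|=1$. For $0<t\le\frac14$, let $A:=B_r(x)\cap\{|\pi|<t\}$. If $A\ne\emptyset$, then $r|S|\ge\frac38$. The two largest singular values of a skew-symmetric matrix coincide, so $A$ lies within distance $Ctr$ of an affine subspace of dimension $n-2$. It is thus covered by $Ct^{2-n}$ balls of radius $tr$, whence $\HH^{n-1}(A\cap\partial\Omega)\le Ctr^{n-1}$. For a small fixed $t$, this and~\eqref{eq:Sigma} give~\eqref{eq:rigid}.

As $\Omega$ is Lipschitz, there is a domain $D$, star-shaped with respect to a ball of radius $r$, with $\Omega\cap B_{3r}(x)\subset D\subset\Omega\cap B_{Cr}(x)$. For smooth $u$, Lemma~\ref{lem:Korn} gives $\pi\in\Rcal$ with $|u-\pi|\le Cr\|e(u)\|_{\Crm(\Ob)}$ on $\overline D$. Together with~\eqref{eq:rigid}, this shows that
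\[
 |u|\le Cr\|e(u)\|_{\Crm(\Ob)}+Cr^{1-n}\|u\|_{\Lrm^1(\Sigma)}\qquad\text{on }\Ob\cap\Sigma_r,
\]
where $\Sigma_r:=\{\dist(\cdot,\Sigma)<3r\}$ and $C$ is independent of $r$. Let $\zeta\in\Crm_c^\infty(\Sigma_r;[0,1])$ equal $1$ near $\Sigma$, with $|\nabla\zeta|\le C/r$. Then
\[
 \biggl|\int\dpr{e(u),\di\nu}\biggr|=\biggl|\int\dpr{e(\zeta u),\di\nu}\biggr|\le C|\nu|(\Sigma_r)\Bigl(\|e(u)\|_{\Crm(\Ob)}+r^{-n}\|u\|_{\Lrm^1(\Sigma)}\Bigr).
\]
Fix $r$ with $C|\nu|(\Sigma_r)\le\eta$. The Hahn--Banach theorem in $\Crm(\Ob;V)\times\Lrm^1(\Sigma)$ provides $\nu'$ with $|\nu'|(\Ob)\le\eta$ and $g\in\Lrm^\infty(\Sigma)$ such that
\[
 \int\dpr{e(u),\di(\nu-\nu')}=\int_\Sigma g\cdot u\dd\HH^{n-1}\qquad\text{for all smooth }u .
\]
In particular $g$ is balanced, and Lemma~\ref{lem:div}(c) yields $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part~(i) is Proposition~\ref{prop:liminf}. Let $\mathscr C^+$ be the $\Gamma$-upper limit, on the compact metrizable space $\M^1(\Ob)$, of the functionals that agree with $\Ce$ on perforated shapes and equal $+\infty$ elsewhere. It is lower semicontinuous and admits recovery sequences, see~\cite{DM}.

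\emph{Step 1: Measures of mass less than one.} We claim that
\begin{equation}\label{eq:sub}
 \mathscr C^+(\widehat\mu)\le\Cb(\mu)\qquad\text{if }\mu\in\M^+(\Ob),\ \mu(\Ob)<1 .
\end{equation}
Let $\Eb(\lambda,\mu)<\infty$ and $-\dive\lambda=f$ in $\R^n\setminus\Sigma$. Deleting the part of $\lambda$ on $\Sigma$ does not increase the energy, so we may assume $|\lambda|(\Sigma)=0$. Apply Lemma~\ref{lem:reaction} to $\nu:=\lambda-F$, and set
\[
 \lambda':=\lambda-\nu',\qquad\mu':=\mu+C_0|\nu'| .
\]
Then $\dive\lambda'=\dive(F+G)$ in $\R^n$, and $\mu'(\Ob)<1$ if $\eta$ is small. By~\eqref{eq:cheap} and subadditivity, $\Eb(\lambda',\mu')\le\Eb(\lambda,\mu)+C_0\eta$.

The fields $F_\e+G$ and $F+G$ satisfy~\eqref{eq:standing}, and $-\dive(F_\e+G)=f_\e$ in $\R^n\setminus\Sigma$. We use Section~\ref{sc:construction} with these fields. Proposition~\ref{prop:mixtures} gives mixtures approximating $(\lambda',\mu')$. For small $t$ their mass is less than $1$, so $\mathscr C^+(\widehat{\rho^t})\le E^t$ by Proposition~\ref{prop:recovery}. Letting $t\downarrow0$ and then $\eta\downarrow0$, we obtain $\mathscr C^+(\widehat\mu)\le\Eb(\lambda,\mu)$ by lower semicontinuity. This proves~\eqref{eq:sub}.

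\emph{Step 2: The upper bound.} Let $\mu\in\M^1(\Ob)$ with $\Cb(\mu)<\infty$. Then $\kappa\le1$, and hence $\kappa<1$. Choose $\mu_0$ with $\mu_0(\Ob)<1$ and $\Cb(\mu_0)<\infty$. For $0<\alpha<1$, the measure $\mu^\alpha:=(1-\alpha)\mu+\alpha\mu_0$ has mass less than $1$. By~\eqref{eq:sub} and the convexity of $\Eb$,
\[
 \mathscr C^+(\widehat{\mu^\alpha})\le(1-\alpha)\Cb(\mu)+\alpha\Cb(\mu_0).
\]
Letting $\alpha\downarrow0$ gives $\mathscr C^+(\mu)\le\Cb(\mu)$. Together with~(i), this proves~(ii) for $\mu$.

Now let $\Cb(\mu)=\infty$. The case just treated, applied to the zero load, provides perforated shapes with $\mu_\e\wsto\mu$. For the actual loads, $\Ce(\mu_\e)\to\infty$ by~(i).

\emph{Step 3: Minima.} If $\kappa<1$, then $\Cb(\widehat{\mu_0})\le\Cb(\mu_0)<\infty$ by~\eqref{eq:cheap}, with $\mu_0$ as above. Part~(ii) gives $\limsup_\e\inf\Ce\le\inf_{\M^1(\Ob)}\Cb$. Every sequence of almost-minimizers has a weakly* convergent subsequence, and its limit $\mu$ satisfies $\Cb(\mu)\le\liminf_\e\inf\Ce$ along that subsequence, by Proposition~\ref{prop:liminf}. This proves~(iii).
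\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Michell}]
Let $j$ be the support function of $K$. Then~\eqref{eq:j} and~\eqref{eq:fixed} hold, and $j^*$ and $\bar j^*$ are the indicator functions of $K$ and $\conv(K\cap\Lambda)$. So $\Eb(\lambda,\mu)$ is finite exactly when $\mu\ge\rho_K(\frac{\di\lambda}{\di|\lambda|})|\lambda|$, and the infimum in the statement equals $\kappa$.

If $a>\kappa$, Theorem~\ref{thm:main}(iii), for the load $f/a$ and $\e=at$, shows that $v(t)\le at$ for small $t$. Conversely, suppose that shapes of volume $\e_k\le at_k$ carry the loads $t_kf$, where $t_k\downarrow0$. Multiplying the stresses by $\e_k/(at_k)\le1$, we see that $\inf\mathscr C_{\e_k}=0$ for the load $f/a$. By Proposition~\ref{prop:liminf}, $\Cb$ vanishes at some probability measure for this load. Hence $\kappa\le a$.
\end{proof}

We end with two examples concerning the hypotheses, and one extension. In both examples $m=1$, $\Sigma=\emptyset$, $\Omega=(0,1)^n$, and $f_\e=f=-\dive F$.

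\begin{rem}[The case $\kappa=1$]\label{rem:critical}
Let $j=|\cdot|$ and $F=e_1\otimes e_1$ on $\Omega$. In both problems, finite energy forces $|\sigma|\le1$, and testing the equilibrium equation with $u=x_1e_1$ gives $\int\sigma_{11}\dd\mu=1$. Since $\Cb(\LL^n\res\Omega)=0$, we have $\kappa=1$. If $\Ce(\one_\omega/\e)$ were finite, then $\sigma=e_1\otimes e_1$ on $\omega$, and so $\partial_1(\one_\omega/\e-\one_\Omega)=0$ in $\R^n$. This is impossible for $\e<1$. Thus $\Ce\equiv\infty$, and $\Gamma$-convergence to $\Cb$ fails.
\end{rem}

\begin{rem}[Anisotropic growth]
In general, $Y(a|F|)$ cannot be replaced by $j^*(aF)$ in~\eqref{eq:fixed}. Let $n=3$, and let $j^*(\tau)=|\tau_{11}|^{3/2}$ if all other entries of $\tau$ lie in $[-1,1]$, and $j^*(\tau)=\infty$ otherwise. Write $x'=(x_2,x_3)$, take a dense sequence $(z_k)$ in $(0,1)^2$, and set
\[
 F:=\phi(x')\,e_1\otimes e_1\ \text{ on }\Omega,\qquad\phi(x'):=\sum_k2^{-k}|x'-z_k|^{-6/5}.
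\]
Then $j^*(F)$ is integrable, $\supp f\subset\partial\Omega$, and $\kappa=0$. Suppose that $\lambda=\sigma\one_\omega/\e$ is admissible with finite energy. Then
\[
 \partial_1(\lambda_{11}-F_{11})=-\partial_2\lambda_{12}-\partial_3\lambda_{13},\qquad|\lambda_{12}|,|\lambda_{13}|\le1/\e .
\]
If $\zeta(x')$ is a cut-off between the discs $B_r(z_k)$ and $B_{2r}(z_k)$, it follows that $|\int(\lambda_{11}-F_{11})\zeta\dd x'|\le Cr/\e$ for almost every $x_1$. But $\lambda$ vanishes on an open box in $\Omega\setminus\overline\omega$. For $z_k$ in the cross-section of this box we get $2^{-k}r^{4/5}\le Cr/\e$ for all small $r$, a contradiction. So $\Ce\equiv\infty$, although $\Cb\not\equiv\infty$.
\end{rem}

\begin{rem}[Incompressible materials]
Let $\Sigma=\emptyset$. Theorem~\ref{thm:main} remains true if in~\eqref{eq:j} the function $j$ is lower semicontinuous with values in $[0,\infty]$, provided that $j(\xi)\le C(1+|\xi|^q)$ for some $q>1$ and all trace-free $\xi$.

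Indeed, the finiteness of $j$ was used only for the continuity of $\bar j$, for the compactness in Lemma~\ref{lem:convex}(a), and for the $\Lrm^1$-bound in Proposition~\ref{prop:liminf}. Let $\tau^D$ denote the trace-free part of $\tau$. The first two properties follow from $W_L(\tau)\ge L|\tau^D|-C_L$, since $|\tau|\le C|\tau^D|$ on $\Lambda$. For the third, let $p=q/(q-1)$. Then $W(\tau)\ge c|\tau^D|^p-C$, so $t^p\le C(t+Y(t))$, and~\eqref{eq:load} gives $\int|\e F_\e|^p\dd x\le C\e$. If the energies are bounded, the divergence-free fields $\tau_\e:=\sigma_\e\one_{\omega_\e}-\e F_\e$ thus satisfy $\int|\tau_\e^D|^p\dd x\le C\e$. The trace of $\tau_\e$ is obtained from $\tau_\e^D$ by second-order Riesz transforms, which are bounded on $\Lrm^p(\R^n)$. Hence $\int|\sigma_\e|^p\dd\mu_\e\le C$.

In particular, for $\Sigma=\emptyset$, Corollary~\ref{cor:Michell} holds for all closed convex neighborhoods $K$ of $0$ on which $\tau^D$ is bounded, such as the yield sets of von Mises and Tresca.
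\end{rem}

\end{document}
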